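\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Global continuation of waves in granular chains]{Global continuation and uniqueness of periodic travelling waves and compactons in granular chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
James proved that an uncompressed chain of beads with Hertzian contacts carries a branch of periodic travelling waves with wavenumbers close to $\pi$. For every contact exponent $\alpha>1$, we prove that this branch extends to all wavenumbers in $(0,2\pi)$, without folds or bifurcations, and that it contains every wave with a symmetric unimodal strain profile. We establish free flight along the branch and justify its long wave asymptotics with an error estimate. The proofs rest on a classification of localized waves. For each speed the Hertzian solitary wave is unique and nondegenerate. For each speed and each positive gap between the beads there is exactly one compacton, and every localized wave is a finite train of copies of it. The uniqueness theorem extends to supersonic solitary waves in Fermi--Pasta--Ulam chains with a convex force law.
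\end{abstract}

\maketitle

\section{Introduction and main results}

Chains of elastic beads are a basic model for the transmission of impacts through granular matter \cite{nest,review}. Two beads that overlap by a small amount $r$ repel each other with a force proportional to $r^\alpha$, where $\alpha=3/2$ for spheres. They exert no force once they separate. An uncompressed chain therefore has no linear waves from which nonlinear ones could be obtained by perturbation.

In dimensionless variables, the displacements of the beads obey
\begin{equation}\label{nc}
\ddot x_n=V'(x_{n+1}-x_n)-V'(x_n-x_{n-1}),\qquad V(x)=\frac{(-x)_+^{1+\alpha}}{1+\alpha},
\end{equation}
where $n\in\Z$, $\alpha>1$ and $x_+=\max(x,0)$. This system is invariant under Galilean transformations and under the scalings $x_n(t)\mapsto b\,x_n(\pm b^{(\alpha-1)/2}t)$, $b>0$. The frequency of a periodic travelling wave can thus be set to one. Writing $x_n(t)=u(qn-t)$ gives
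\begin{equation}\label{ad}
u''(\xi)=V'(u(\xi+q)-u(\xi))-V'(u(\xi)-u(\xi-q)),\qquad u(\xi+2\pi)=u(\xi).
\end{equation}

For $q=\pi$ there is a binary oscillation $u_{\rm b}$. It is the odd solution of $u''+2^\alpha|u|^{\alpha-1}u=0$ with minimal period $2\pi$ and $u'(0)>0$. James \cite{james} continued it to a $C^1$ branch of odd solutions of \eqref{ad} for $q$ near $\pi$, and proved that the beads then spend part of each period in free flight. For $\alpha=3/2$ he followed the branch numerically down to small $q$, derived a formal long wave approximation, and inferred from the computed profiles that compactons exist. He left proofs of these three findings as open problems.

Variational methods give periodic waves of arbitrary wavelength for large classes of potentials \cite{fv,pankov,herr,ckbr}. They also give solitary waves \cite{fw,herr}, including the Hertzian one \cite{mackay,sk}, whose tails decay doubly exponentially \cite{ep}. Convergence of periodic waves to solitary waves is studied in \cite{pankov,herr}. These constructions do not show that the waves are unique or that they form a curve. For nonintegrable chains, the uniqueness results that we know concern the near-sonic limit \cite{fp}, the high-energy limit \cite{hm1}, and bilinear force laws \cite{hm2}. Herrmann and Matthies \cite{hm2} conjectured that even unimodal waves are unique for general superlinear forces.

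Our first theorem makes the result of \cite{james} global and adds uniqueness. The \emph{overlap} of a solution $u$ is
$$R(\xi)=u(\xi-q/2)-u(\xi+q/2),$$
and a \emph{contact interval} is a component of $\{R>0\}$. We write $X_k$ for the space of odd $2\pi$-periodic $C^k$ functions. We denote by $y_{\rm sol}$ the odd profile of the solitary wave $x_n(t)=y_{\rm sol}(n-t)$, which is unique by corollary \ref{cor} below, and we set $k_\alpha=y_{\rm sol}(-\infty)>0$.

\begin{theorem}\label{thm1}
Let $\alpha>1$. There is a map $q\mapsto u_q$ in $C^1((0,2\pi),X_2)$ such that $u_q$ is a nonzero solution of \eqref{ad}, $u_\pi=u_{\rm b}$, $u_{2\pi-q}(\xi)=-u_q(\xi+\pi)$, and the following hold.

\smallskip\noindent
{\rm(i) Uniqueness.} Let $u$ be a nonconstant solution of \eqref{ad} whose overlap has at least one of these two properties:
\begin{itemize}
\item[(a)] a translate of $R$ is even and monotone on $[0,\pi]$;
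\item[(b)] there is one contact interval per period, and $R(\xi_0-q/2)\le0$, $R(\xi_0+q/2)\le0$ for some $\xi_0$, so that each bead is at some time pushed by neither neighbour.
\end{itemize}
Then $u$ is a translate of $u_q$ plus a constant. The wave $u_q$ has both properties.

\smallskip\noindent
{\rm(ii) Nondegeneracy.} The $2\pi$-periodic solutions of the linearization of \eqref{ad} at $u_q$ are spanned by $1$ and $u_q'$. The curve $\{(u_q,q)\}$ is a connected component of the set of solutions in $X_2\times(0,2\pi)$, and near $q=\pi$ it is the branch of \cite{james}.

\smallskip\noindent
{\rm(iii) Free flight.} For $q\in(0,\pi)$ there is a number $\ell(q)$ with
$$\frac{\pi-q}{2}\le\ell(q)<\pi-q$$
such that $u_q$ is linear and increasing on $[-\ell(q),\ell(q)]$ and strictly concave on $[\ell(q),\pi]$. Bead $n$ touches neither neighbour exactly when $qn-t\in(-\ell(q),\ell(q))+2\pi\Z$.

\smallskip\noindent
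{\rm(iv) Long wave limit.} As $q\to0$,
\begin{equation}\label{lw}
\sup_{0\le\xi\le2\pi}\Big|q^{\frac2{\alpha-1}}u_q(\xi)-\frac{k_\alpha}{\pi}(\xi-\pi)-y_{\rm sol}\Big(\frac{\xi-\pi}{q}\Big)\Big|=O(q),
\end{equation}
and $\|u_q\|_\infty\sim k_\alpha q^{2/(1-\alpha)}$. The mean number of beads in a compressed packet, $N(q)=2(\pi-\ell(q))/q$, satisfies
\begin{equation}\label{Nq}
N(q)=\frac{2}{\log\alpha}\,\log\log\frac1q+O(1).
\end{equation}
\end{theorem}

Estimate \eqref{lw} justifies the matched expansion of \cite[section 3.2]{james}. The computations reported there give $N(\pi/50)\approx4.8$ for $\alpha=3/2$, close to the width of Nesterenko's approximate soliton. Formula \eqref{Nq} shows that $N$ is nevertheless unbounded.

\medskip

We deduce theorem \ref{thm1} from a classification of localized waves. Let $\chi$ be the indicator function of $[-1/2,1/2]$, let $\Lambda(s)=(\chi*\chi)(s)=(1-|s|)_+$, and let $C_0$ be the space of continuous functions on $\R$ that vanish at infinity. Consider the equation
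\begin{equation}\label{fp}
\rho=\Lambda*F(\rho)
\end{equation}
under the hypothesis
\begin{equation}\tag{H}
\begin{gathered}
F\in C^1(\R)\text{ is convex and nondecreasing},\\
F(0)=0,\qquad F'(0)<1<\lim_{v\to+\infty}F'(v)\le\infty .
\end{gathered}
\end{equation}
Set $d=\max\{v\ge0:F(v)=0\}$. A \emph{pulse} is a nonzero solution of \eqref{fp} in $C_0$ that is even and nonincreasing on $[0,\infty)$.

\begin{theorem}\label{thm2}
Under {\rm(H)}, equation \eqref{fp} has exactly one pulse $\rho$. The bounded solutions of $v=\Lambda*(F'(\rho)v)$ are the multiples of $\rho'$.

If $d=0$, every nonzero solution in $C_0$ is a translate of $\rho$.

If $d>0$, then $\{\rho>d\}$ is a bounded interval $(-a,a)$ and $\rho$ has support $[-a-1,a+1]$. The nonzero solutions in $C_0$ are exactly the finite sums $\sum_j\rho(\cdot-s_j)$ with $s_{j+1}-s_j\ge2a+1$.
\end{theorem}

To apply this to \eqref{nc}, define a \emph{localized wave} with speed $c>0$ and gap $\Delta\in\R$ as a solution of the form
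$$x_{n+1}(t)-x_n(t)=\Delta-\rho(n+\tfrac12-ct),\qquad 0\ne\rho\in C_0 .$$
A negative gap is a precompression. By scaling we may take $c=1$, and the gap becomes $\delta=c^{-2/(\alpha-1)}\Delta$. Put
\begin{equation}\label{Fd}
F_\delta(v)=(v-\delta)_+^\alpha-(-\delta)_+^\alpha .
\end{equation}
Then \eqref{nc} gives $\rho''=(\Lambda*F_\delta(\rho))''$. Since $\rho\in C_0$, this is \eqref{fp} with $F=F_\delta$, the integral form used in \cite{ep} for $\delta=0$. Conversely, each solution of \eqref{fp} yields the wave
\begin{equation}\label{wave}
x_n(t)=\delta n-\int_0^{n-t}\chi*F_\delta(\rho)\,ds ,
\end{equation}
and $\rho$ determines the wave up to a Galilean transformation. Hypothesis (H) holds for $\delta>-\alpha^{-1/(\alpha-1)}$, with $d=\delta_+$. Theorem \ref{thm2} therefore has the following consequence.

\begin{corollary}\label{cor}
Let $\alpha>1$ and $c>0$, and identify waves that differ by a translation or a Galilean transformation. If $\Delta=0$, or if $\Delta<0$ and $c^2>\alpha|\Delta|^{\alpha-1}$, there is exactly one localized wave. If $\Delta>0$, there is exactly one localized wave in which each contact closes only once. It is a compacton: each bead is at rest outside a bounded time interval. Every other localized wave is a finite train of copies of this compacton.
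\end{corollary}

No symmetry, sign or monotonicity is assumed in the corollary. Theorem \ref{thm2} also applies to a Fermi--Pasta--Ulam chain whose force $G$ is $C^1$, increasing and convex on $[0,\infty)$ with $G(0)=0$. One takes $F=G/c^2$, extended linearly to $v<0$. For instance, $G(v)=v+v^2$ and $G(v)=v+v^3$ each give exactly one positive solitary wave for every $c>1$. This proves the solitary wave case of the conjecture of \cite{hm2} for the kernel $\Lambda$ and convex $C^1$ forces.

\medskip

The central step is to show that every pulse is nondegenerate and has Morse index one. For odd perturbations this is a Perron--Frobenius argument, as in \cite{hm2}. For even perturbations we use the log-concavity of $\Lambda$ and the exterior square of the linearized operator, following an idea of Gantmacher and Krein \cite{gk,karlin}. Total positivity has been applied to solitary waves of dispersive equations in \cite{albert,al}, and to uniqueness for other nonlocal equations in \cite{lu,xzz}. Our kernel has compact support, so its minors are not strictly positive, and a parity argument takes the place of strict positivity. We obtain symmetry by the integral form of the moving plane method \cite{clo}. We pass from nondegeneracy to uniqueness by continuation, in the manner of \cite{fl}, starting from a regime of binary collisions. The Morse index then shows that the wavelength of a periodic train of compactons is a strictly monotone function of the gap, which leads to theorem \ref{thm1}.

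Section \ref{sec2} contains the proof of theorem \ref{thm2}, and section \ref{sec3} that of theorem \ref{thm1}. Section \ref{sec4} lists what remains open.

\section{Solitary waves and compactons}\label{sec2}

Throughout this section $F$ satisfies (H). Thus $F'(d)=F'(0)<1$ and $F'>0$ on $(d,\infty)$. If $d>0$, then $F=F'=0$ on $[0,d]$. For bounded continuous $f$ we have
\begin{equation}\label{der}
\begin{aligned}
(\Lambda*f)'(s)&=\int_s^{s+1}f-\int_{s-1}^sf,\\
(\Lambda*f)''(s)&=f(s+1)-2f(s)+f(s-1).
\end{aligned}
\end{equation}
For odd $g$ we have
\begin{equation}\label{odd}
(\Lambda*g)(s)=\int_0^\infty K(s,t)g(t)\,dt,\qquad K(s,t)=\Lambda(s-t)-\Lambda(s+t).
\end{equation}
When $s,t>0$, one has $0\le K(s,t)\le\Lambda(s-t)$, and $K(s,t)>0$ if and only if $|s-t|<1$.

Every solution $\rho\in C_0$ of \eqref{fp} is nonnegative. Indeed, $F(v)\ge F'(0)v$ gives $\inf\rho\ge F'(0)\inf\rho$. If $d=0$ and $\rho(s)=0$, then $\rho$ vanishes on $[s-1,s+1]$, hence everywhere. So nonzero solutions are positive when $d=0$.

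\subsection{Symmetry and splitting}

We call a solution \emph{indecomposable} if $F(\rho)$ does not vanish on any interval of length one lying between two points where it is positive. This is automatic when $d=0$.

\begin{lemma}\label{sym}
A nonzero indecomposable solution in $C_0$ is a translate of a pulse. For a pulse, $\{\rho>d\}=(-a,a)$ with $0<a\le\infty$, and $a=\infty$ if and only if $d=0$. Moreover $\rho'<0$ on $(0,a+1)$.
\end{lemma}

\begin{proof}
Let $f=F(\rho)$ and
$$v_\lambda(t)=\rho(\lambda-t)-\rho(\lambda+t),\qquad g_\lambda(t)=f(\lambda-t)-f(\lambda+t).$$
These functions are odd and $v_\lambda=\Lambda*g_\lambda$. Fix $\varepsilon>d$ with $F'(\varepsilon)<1$, and put
$$\nu_\lambda=\sup_{t>0}(-v_\lambda(t))_+,\qquad B_\lambda=\{t>0:\ v_\lambda(t)<0,\ \rho(\lambda+t)>\varepsilon\}.$$
For $t>0$, we have $g_\lambda(t)\ge0$ where $v_\lambda(t)\ge0$, and $g_\lambda(t)\ge-F'(\rho(\lambda+t))\nu_\lambda$ elsewhere. By \eqref{odd},
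\begin{equation}\label{mp}
\nu_\lambda\le\big(F'(\varepsilon)+F'(\|\rho\|_\infty)\,|B_\lambda|\big)\,\nu_\lambda .
\end{equation}
For large $\lambda$ the set $B_\lambda$ is empty, so $\nu_\lambda=0$. Let $\lambda_0$ be the infimum of the $\lambda$ such that $\nu_{\lambda'}=0$ for all $\lambda'\ge\lambda$. It is finite, since $\rho$ is not monotone on $\R$. After a translation, $\lambda_0=0$. Then $v_0\ge0$ and $g_0\ge0$ on $(0,\infty)$, and $\rho$ is nonincreasing there. Write $\{t>0:\rho(t)>d\}=(0,b)$ with $0\le b\le\infty$.

Suppose that $v_0>0$ on $(0,b)$, or that $b=0$. Then each $t>0$ lies outside $B_\lambda$ for $|\lambda|$ small, and these sets are uniformly bounded. Hence $|B_\lambda|\to0$ as $\lambda\to0$, and \eqref{mp} contradicts the definition of $\lambda_0$.

So $v_0$ has a zero $t_0\in(0,b)$. By \eqref{odd}, $g_0(t)=0$ for all $t>0$ with $|t-t_0|<1$. On $(0,b)$ the functions $g_0$ and $v_0$ have the same zeros, because $F$ is strictly increasing on $[d,\infty)$. It follows that $v_0=0$ on $(0,b)$ and $g_0=0$ on $(0,b+1)$. If $b<\infty$, then $f=0$ on $[b,\infty)$ and on $[-b-1,-b]$, hence on $(-\infty,-b]$ by indecomposability. In all cases $g_0\equiv0$, so $\rho$ is even.

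Now let $\rho$ be a pulse. The description of $\{\rho>d\}$ follows from monotonicity and the remarks before the lemma. We have $\rho'=\Lambda*(F'(\rho)\rho')$ and $\rho'\le0$ on $(0,\infty)$. By \eqref{odd}, the zero set of $\rho'$ in $(0,a)$ is open and closed. It is not all of $(0,a)$, since $\rho$ drops from $\rho(0)>d$ to $d$ on this interval. Hence $\rho'<0$ on $(0,a)$, and on $(0,a+1)$ by \eqref{odd} again.
\end{proof}

We call $(-a,a)$ the \emph{active interval} of the pulse. When $d>0$, the support of the pulse is $[-a-1,a+1]$. The next two lemmas show how such pulses are separated and combined.

\begin{lemma}\label{split}
Let $d>0$ and let $\rho\ge0$ be a nonzero continuous solution of \eqref{fp}. Assume that $\rho\in C_0$, or that $\rho$ is periodic and $F(\rho)$ vanishes on some interval of length one. Then $\rho$ is a sum of translates of pulses whose active intervals are at mutual distances at least one. The union of these intervals is $\{\rho>d\}$, and on each of them $\rho$ equals the corresponding term. The sum is finite if $\rho\in C_0$.
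\end{lemma}

\begin{proof}
Let $Z$ be the union of all closed intervals of length one on which $f=F(\rho)$ vanishes. The components $(b_1,b_2)$ of $\R\setminus Z$ are bounded and at mutual distances at least one. There are finitely many of them if $\rho\in C_0$. For each component put $\tilde f=f\,1_{[b_1,b_2]}$ and $\tilde\rho=\Lambda*\tilde f$. Then $\tilde\rho=\rho$ on $[b_1,b_2]$. On the two adjacent unit intervals $0\le\tilde\rho\le\rho\le d$, and $\tilde\rho=0$ elsewhere. Thus $F(\tilde\rho)=\tilde f$, and $\tilde\rho$ is a nonzero indecomposable solution. These solutions add up to $\rho$, and lemma \ref{sym} applies to each of them.
\end{proof}

\begin{lemma}\label{glue}
Let $d>0$, let $\rho$ be a pulse, and let $(s_j)$ be a finite or infinite sequence with $s_{j+1}-s_j\ge2a+1$. Then $\bar\rho=\sum_j\rho(\cdot-s_j)$ solves \eqref{fp}, and $F(\bar\rho)=\sum_jF(\rho(\cdot-s_j))$. On each interval $(s_j+a,s_{j+1}-a)$, the function $\bar\rho$ is convex and smaller than $d$.
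\end{lemma}

\begin{proof}
On $[s_j-a,s_j+a]$ only the $j$th term is nonzero. By \eqref{der}, $\rho$ is convex on $[a,\infty)$ and on $(-\infty,-a]$. So $\bar\rho$ is convex on $[s_j+a,s_{j+1}-a]$. It equals $d$ at both ends and has slope $\rho'(a)<0$ at the left end, hence $\bar\rho<d$ inside. Before a first or after a last active interval, only one term is nonzero. This gives the formula for $F(\bar\rho)$, and \eqref{fp} follows by summation.
\end{proof}

\subsection{The linearized problem}

Fix a pulse $\rho$ and let $w=F'(\rho)$. This function is positive on $J=(-a,a)$ and zero elsewhere. On $H=L^2(J)$ define
$$A\varphi=\sqrt w\ \Lambda*(\sqrt w\,\varphi).$$
The operator $A$ is bounded and self-adjoint, and it is nonnegative because $\Lambda=\chi*\chi$. It preserves the subspaces $H_e$ and $H_o$ of even and odd functions. If $d>0$ it is compact. If $d=0$ it differs from $F'(0)\Lambda*$ by a compact operator, since $\sqrt w-\sqrt{F'(0)}\in C_0$. In both cases its spectrum above $F'(0)$ consists of isolated eigenvalues of finite multiplicity, with eigenfunctions that are continuous on $J$. As $\rho'\in L^1\cap L^\infty$, the function $\psi=-\sqrt w\,\rho'$ belongs to $H_o$. It satisfies $A\psi=\psi$ and is positive on $(0,a)$.

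\begin{lemma}\label{spec}
On $H_o$ one has $A\le I$. On $H_e$ there is exactly one eigenvalue in $[1,\infty)$, counted with multiplicity, and it is larger than $1$. The kernel of $A-I$ in $H$ is $\R\psi$.
\end{lemma}

\begin{proof}
\emph{Odd functions.} Let $\kappa(s,t)=\sqrt{w(s)}K(s,t)\sqrt{w(t)}$, and write $\varphi\in H_o$ as $\varphi=h\psi$. From $A\psi=\psi$ we obtain
$$\langle\varphi,(I-A)\varphi\rangle=\int_0^a\!\!\int_0^a\kappa(s,t)\,\psi(s)\psi(t)\,(h(s)-h(t))^2\,ds\,dt\ge0 .$$
Equality forces $h$ to be constant, because $\kappa>0$ for $|s-t|<1$.

\emph{Even functions.} We have $\langle|\psi|,A|\psi|\rangle>\langle\psi,A\psi\rangle=\|\psi\|^2$. So the top of the spectrum on $H_e$ is an eigenvalue $\lambda_1>1$, with an eigenfunction $\phi$. Suppose that there is another even eigenfunction $\varphi\perp\phi$, with eigenvalue $\lambda\ge1$. Define
$$\Theta(s,t)=\phi(s)\varphi(t)-\varphi(s)\phi(t),\qquad\tilde\Theta(s,t)=\operatorname{sgn}(t-s)\,|\Theta(s,t)| .$$
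Both functions are nonzero, continuous and antisymmetric, and $(A\otimes A)\Theta=\lambda_1\lambda\,\Theta$.

On antisymmetric functions restricted to $\{s<t\}$, the operator $A\otimes A$ has the kernel
$$\sqrt{w(s)w(t)w(s')w(t')}\,\big[\Lambda(s-s')\Lambda(t-t')-\Lambda(s-t')\Lambda(t-s')\big],$$
where $s<t$ and $s'<t'$. The numbers $s-s'$ and $t-t'$ lie between $s-t'$ and $t-s'$, and the two pairs have the same sum. Since $\Lambda$ is log-concave, the kernel is nonnegative. Consequently
\begin{equation}\label{wedge}
\langle\tilde\Theta,(A\otimes A)\tilde\Theta\rangle\ge\langle\Theta,(A\otimes A)\Theta\rangle\ge\lambda_1\|\tilde\Theta\|^2 .
\end{equation}

Taking the modulus has changed the parity: $\tilde\Theta(-s,-t)=-\tilde\Theta(s,t)$. Hence $\tilde\Theta(s,t)=\Psi(s,t)-\Psi(t,s)$ with $\Psi\in H_e\otimes H_o$, and \eqref{wedge} becomes $\langle\Psi,(\lambda_1-A\otimes A)\Psi\rangle\le0$. On $H_e\otimes H_o$,
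$$\lambda_1-A\otimes A=\lambda_1\,I\otimes(I-A)+(\lambda_1-A)\otimes A$$
is a sum of two nonnegative operators, so both annihilate $\Psi$. The first gives $\Psi=h\otimes\psi$ with $h\in H_e$. The second gives $Ah=\lambda_1h$, so $h$ is continuous. Therefore
$$\tilde\Theta(s,t)=h(s)\psi(t)-h(t)\psi(s)\qquad\text{for all }s,t\in J .$$
But $\Theta(s,-s)=0$, because $\phi$ and $\varphi$ are even. Setting $t=-s$ yields $h\psi=0$. Then $h=0$ and $\Theta=0$, a contradiction.
\end{proof}

Let $E$ be the space of even functions in $C_0$, with the supremum norm.

\begin{lemma}\label{inv}
The bounded solutions of $v=\Lambda*(wv)$ are the multiples of $\rho'$. The operator $v\mapsto v-\Lambda*(wv)$ is invertible on $E$.
\end{lemma}

\begin{proof}
Since $w\le\gamma<1$ outside a bounded set, a bounded solution satisfies $\sup_{|t|\ge s+1}|v|\le\gamma\sup_{|t|\ge s}|v|$ for large $s$. It thus decays exponentially, and $\sqrt w\,v\in\ker(A-I)$. By lemma \ref{spec}, $wv$ is a multiple of $w\rho'$, so $v$ is a multiple of $\rho'$.

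On $E$ the operator is therefore injective. It is the difference of $I-F'(0)\Lambda*$, which is invertible, and $v\mapsto\Lambda*((w-F'(0))v)$, which is compact by the Arzel\`a--Ascoli theorem. Hence it is invertible.
\end{proof}

The inequality $A\le I$ on $H_o$ also provides an a priori bound. For $b>0$ let $\sigma_b(s)=\operatorname{sgn}(s)1_{[-b,b]}(s)$ and $\mu(b)=\|\chi*\sigma_b\|_2^2/\|\sigma_b\|_2^2$. Then $\mu(b)>0$, and $\mu(b)\ge1-1/b$ because $|\chi*\sigma_b|=1$ for $1/2\le|s|\le b-1/2$. Every pulse satisfies
\begin{equation}\label{key}
\mu(b)\,F'(\rho(b))\le1\qquad\text{for all }b>0 .
\end{equation}
For $b<a$, test $A\le I$ with $\sigma_b/\sqrt w$ and use $w\ge w(b)$ on $[-b,b]$. For $b\ge a$ the left side is zero.

\subsection{Binary collisions}

We now take $F=F_\delta$ with $\delta>0$, and write $r=\rho-\delta$ and $f=r_+^\alpha$. When $a\le1/2$, the wave \eqref{wave} is a succession of collisions between two beads.

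\begin{lemma}\label{bin}
There is $\delta_*>0$ such that $F_\delta$ has no pulse with $a\le1/2$ if $\delta<\delta_*$, and exactly one if $\delta\ge\delta_*$. For $\delta=\delta_*$ this pulse has $a=1/2$ and $\int f=2\delta_*$. If $\delta$ is large enough, there is no pulse with $a>1/2$.
\end{lemma}

\begin{proof}
If $a\le1/2$, then \eqref{der} gives
$$r''=-2r^\alpha\ \text{ and }\ r>0\ \text{ on }(-a,a),\qquad r(\pm a)=0 .$$
By scaling, this problem has exactly one even solution for each $a$. Its mass $m=\int_{-a}^ar^\alpha$ equals $(2a)^{-(\alpha+1)/(\alpha-1)}\bar m$, where $\bar m$ is the value for $a=1/2$. Since $\Lambda(a-t)=1-a+t$ on $[-a,a]$, the condition $\rho(a)=\delta$ reads
\begin{equation}\label{da}
\delta=(1-a)\,m=(1-a)(2a)^{-\frac{\alpha+1}{\alpha-1}}\,\bar m .
\end{equation}
The right side is a decreasing bijection from $(0,1/2]$ onto $[\delta_*,\infty)$, with $\delta_*=\bar m/2$.

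Conversely, take this solution $r$, define $\delta$ by \eqref{da}, and put $\rho=\Lambda*(r^\alpha1_{[-a,a]})$. Then $\rho$ is even, and nonincreasing on $[0,\infty)$ by \eqref{odd}. On $[-a,a]$, the functions $\rho-\delta$ and $r$ have the same second derivative and boundary values, so they agree. Outside this interval $\rho\le\delta$. Thus $\rho$ is a pulse.

Now consider a pulse with $a>1/2$. By \eqref{key}, $r\le C_1$ on $[1/4,\infty)$, where $C_1$ depends only on $\alpha$. For $s\in[1/4,1/2]$, formula \eqref{der} gives $-r'(s)\ge\int_{-1/4}^{1/4}f-C_1^\alpha$. Integrating and using $r(1/2)>0$, we find $\int_{-1/4}^{1/4}f\le4C_1+C_1^\alpha$. Therefore $\delta<\rho(0)\le\int_{-1}^1f\le4C_1+3C_1^\alpha$.
\end{proof}

\subsection{Continuation of pulses}

\begin{lemma}\label{count}
Let $(F^\tau)$ be a family of functions satisfying {\rm(H)}, indexed by an interval, such that $(\tau,v)\mapsto F^\tau(v)$ is $C^1$. Then the number of pulses is finite and independent of $\tau$. Locally, the pulses are $C^1$ functions of $\tau$ with values in $E$.
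\end{lemma}

\begin{proof}
Fix $\tau_0$. The convex function $F^{\tau_0}(v)-v$ has a unique positive zero. It is negative between $0$ and this zero, and has positive slope at it. So we can choose $0<\theta_1<\theta$ and $\gamma<1<\beta$ such that, for all $\tau$ near $\tau_0$, the function $F=F^\tau$ satisfies $F'(\theta_1)\ge\beta$ and $F(\theta)\le\gamma\theta$. It follows that
$$d<\theta_1,\qquad F(v)\le\gamma v\ \text{ on }[0,\theta],\qquad F(v)\ge v-\theta\ \text{ on }[0,\infty).$$

\emph{Compactness.} Let $\rho$ be a pulse for such an $F$, and let $M=\rho(0)$. From $M\le F(M)$ we get $M>\theta$. Choose $S$ with $\beta\mu(S)>1$. Then $\rho(S)<\theta$ by \eqref{key}, and
$$\rho(s)\le F(\rho(s-1))\le\gamma\rho(s-1)\qquad\text{for }s\ge S+1 .$$
So the pulses decay uniformly.

Since $\chi\le2\Lambda$, we have $0\le\chi*F(\rho)\le2M$, and \eqref{der} gives $|\rho'|\le2M$. Thus $\rho\ge M/2$ on $[-1/4,1/4]$. Iterating the inequality $\rho\ge\Lambda*\rho-\theta$ gives $\rho\ge\Lambda^{*j}*\rho-j\theta$, where $\Lambda^{*j}$ is the $j$-fold convolution power. For a fixed integer $j>S+1$ we obtain
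$$(j+1)\,\theta\ge\frac M2\int_{-1/4}^{1/4}\Lambda^{*j}(S-t)\,dt .$$
The integral is positive, so $M$ is uniformly bounded. By the Arzel\`a--Ascoli theorem, any sequence of pulses with $\tau_n\to\tau_0$ has a subsequence that converges in $E$ to a pulse for $\tau_0$.

\emph{Local branches.} The map $(\tau,\rho)\mapsto\rho-\Lambda*F^\tau(\rho)$ is $C^1$ with values in $E$. By lemma \ref{inv} and the implicit function theorem, each pulse $\rho$ for $\tau_0$ lies on a locally unique $C^1$ branch of solutions $\rho^\tau\in E$.

We claim that $\rho^\tau$ is a pulse for $\tau$ near $\tau_0$. By lemmas \ref{sym} and \ref{split}, it is a sum of translates of pulses, each of height larger than $\theta$. If there were at least two terms, we could find $s_1<s_2<s_3$ with $\rho^\tau(s_1)>\theta$, $\rho^\tau(s_2)<\theta_1$ and $\rho^\tau(s_3)>\theta$. Since $\rho(s_2)\ge\min(\rho(s_1),\rho(s_3))$, this is impossible when $\|\rho^\tau-\rho\|_\infty<(\theta-\theta_1)/2$. So $\rho^\tau$ is a translate of one pulse. As it is even and has a unique maximum point, it is a pulse.

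The set of pulses for $\tau_0$ is compact and discrete, hence finite. By compactness, every pulse for $\tau$ near $\tau_0$ lies on one of the local branches. The number of pulses is therefore locally constant.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm2}]
By lemma \ref{bin}, $F_\delta$ has exactly one pulse when $\delta$ is large. The family $(1-\tau)F_\delta+\tau F$, $0\le\tau\le1$, satisfies the assumptions of lemma \ref{count}. Hence $F$ has exactly one pulse. The remaining assertions follow from lemmas \ref{sym}, \ref{split}, \ref{glue} and \ref{inv}.
\end{proof}

\section{Global continuation of periodic travelling waves}\label{sec3}

Let $\rho_\delta$ be the pulse of $F_\delta$. By lemma \ref{count} applied to \eqref{Fd}, the map $\delta\mapsto\rho_\delta\in E$ is $C^1$ on an open interval containing $[0,\infty)$. For $\delta\ge0$ we set
$$r_\delta=\rho_\delta-\delta,\qquad f_\delta=(r_\delta)_+^\alpha,\qquad m(\delta)=\int_\R f_\delta ,$$
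and denote by $a(\delta)$ the half-length of the active interval.

Let $u$ solve \eqref{ad}. Put $L=2\pi/q$ and
\begin{equation}\label{resc}
y(s)=q^{\frac2{\alpha-1}}u(\pi+qs),\qquad r(s)=y(s-\tfrac12)-y(s+\tfrac12),\qquad f=r_+^\alpha .
\end{equation}
These functions are $L$-periodic, and $r$ is the rescaled overlap. Equation \eqref{ad} becomes $y''=-(\chi*f)'$. Integrating once and using $r=-\chi*y'$, we get
\begin{equation}\label{per}
y'=\delta-\chi*f,\qquad r+\delta=\Lambda*r_+^\alpha,\qquad\delta=\frac1L\int_0^Lr_+^\alpha .
\end{equation}
If $u$ is nonconstant, then $\delta>0$ and $r+\delta$ is a nonnegative periodic solution of \eqref{fp} with $F=F_\delta$. Conversely, if an $L$-periodic function $r$ satisfies the last two equations in \eqref{per}, the first one defines a solution of \eqref{ad}, uniquely up to a constant.

\subsection{The wavelength as a function of the gap}

By \eqref{per}, a periodic train of copies of $\rho_\delta$, one per period, must have the wavelength $\mathcal L(\delta)=m(\delta)/\delta$.

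\begin{lemma}\label{mono}
For all $\delta>0$ one has $m'(\delta)<m(\delta)/\delta$. The function $\mathcal L$ is a decreasing $C^1$ bijection from $(0,\delta_*]$ onto $[2,\infty)$, and $\mathcal L<2$ on $(\delta_*,\infty)$.
\end{lemma}

\begin{proof}
The active intervals are locally uniformly bounded for $\delta>0$, so $m$ is $C^1$ there. Write $r=r_\delta$, $w=\alpha r_+^{\alpha-1}$ and $z=\partial_\delta r_\delta$. Then $m'=\int wz$, and
\begin{equation}\label{z}
\Lambda*(wz)-z=1,\qquad\Lambda*(wr)-r=(\alpha-1)r+\alpha\delta .
\end{equation}
On even functions consider the symmetric form $Q(v_1,v_2)=\langle\sqrt w\,v_1,(A-I)\sqrt w\,v_2\rangle$. From \eqref{z},
$$Q(z,z)=m',\qquad Q(r,z)=\alpha m,\qquad Q(r,r)=\alpha(\alpha-1)\int r_+^{\alpha+1}+\alpha^2\delta m .$$
In particular $Q(r,r)>\alpha^2\delta m>0$. By lemma \ref{spec}, $Q$ is not positive definite on any two-dimensional space. Hence $Q(z,z)Q(r,r)\le Q(r,z)^2$, and
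$$m'\le\frac{\alpha^2m^2}{Q(r,r)}<\frac m\delta .$$
Thus $\mathcal L'<0$. Lemma \ref{bin} gives $\mathcal L(\delta_*)=2$. Finally $\mathcal L(\delta)\to\infty$ as $\delta\to0$, because $f_\delta\to f_0\ne0$ uniformly.
\end{proof}

For $q\in(0,\pi]$, we let $\delta(q)\in(0,\delta_*]$ be the unique solution of $\mathcal L(\delta)=2\pi/q$.

\subsection{Periodic trains of compactons}

To use lemma \ref{glue}, we must check that this wavelength leaves enough room between the pulses.

\begin{lemma}\label{cheb}
Let $f\ge0$ be even, nonincreasing on $[0,\infty)$ and zero outside $[-a,a]$, with finite integral $m$. Then
$$(\Lambda*f)(a+h)\le\frac{m}{4a}\,(1-h)^2\qquad\text{for }0\le h\le1 .$$
\end{lemma}

\begin{proof}
We have $(\Lambda*f)(a+h)=\int_{-a}^afg$, where $g(t)=\frac12(\Lambda(a+h-t)+\Lambda(a+h+t))$. Since $\Lambda$ is convex on $[0,\infty)$, the even function $g$ is convex on $[-a,a]$, hence nondecreasing on $[0,a]$. Chebyshev's inequality for oppositely monotone functions gives
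$$\int_{-a}^afg\le\frac m{2a}\int_{-a}^ag\le\frac m{2a}\int_h^1\Lambda=\frac m{4a}(1-h)^2 .\qedhere$$
\end{proof}

Fix $q\in(0,\pi]$, and let $L=2\pi/q$, $\delta=\delta(q)$ and $a=a(\delta)$. By lemma \ref{bin}, $a\ge1/2$, with equality only for $q=\pi$. Lemma \ref{cheb} with $h=0$ gives $\delta=\rho_\delta(a)\le m(\delta)/(4a)$. Therefore
\begin{equation}\label{room}
L\ge4a\ge2a+1 .
\end{equation}
By lemma \ref{glue}, the function $r=\sum_{j\in\Z}\rho_\delta(\cdot-jL)-\delta$ satisfies the last two equations in \eqref{per}, with $r_+^\alpha=\bar f:=\sum_jf_\delta(\cdot-jL)$. We define $u_q$ through \eqref{resc}, with $y(0)=0$. The function $\chi*f_\delta$ vanishes for $|s|\ge a+1/2$, so \eqref{room} gives
\begin{equation}\label{y}
y(s)=\delta s-\int_0^s\chi*f_\delta\qquad\text{for }|s|\le L/2 .
\end{equation}
Since $y$ is odd and $L$-periodic, $u_q\in X_2$. The formula $y''(s)=\bar f(s-\frac12)-\bar f(s+\frac12)$ shows that $u_q''(\xi)$ is jointly continuous in $(q,\xi)$. Hence $q\mapsto u_q\in X_2$ is continuous on $(0,\pi]$.

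\subsection{Uniqueness and nondegeneracy}

\begin{proof}[Proof of theorem \ref{thm1}{\rm(i)} for $q\le\pi$]
The rescaled overlap of $u_q$ is even and decreases on $[0,a]$. On $[a,L-a]$ it is convex, symmetric about $L/2$ and nonpositive, by lemma \ref{glue}. So (a) holds, and (b) follows from \eqref{room}.

Now let $u$ be any nonconstant solution satisfying (a) or (b), and let $r$ and $\delta$ be given by \eqref{resc} and \eqref{per}. The function $r$ has zero mean and is somewhere positive. In both cases we may translate it so that $\{r>0\}=(-a,a)+L\Z$ for some $a\in(0,L/2)$. We claim that the length $h=L-2a$ of the remaining intervals is at least one.

In case (b), there are two points at distance one where $r\le0$. If no contact interval lies between them, then $h\ge1$. Otherwise $2a\le1$, and $h\ge1$ because $L\ge2$.

In case (a), the function $f_1=r_+^\alpha1_{[-a,a]}$ is even and nonincreasing on $[0,\infty)$, with integral $m=L\delta$. Suppose that $h<1$. Only the contact intervals centred at $0$ and $L$ contribute to $\Lambda*r_+^\alpha$ at the point $a$. By lemma \ref{cheb},
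$$\frac mL=\delta=(\Lambda*f_1)(a)+(\Lambda*f_1)(a+h)\le\frac m{2a}\Big(1-h+\frac{h^2}2\Big).$$
As $2a=L-h$, this reduces to $1/L\ge1-h/2>1/2$, which contradicts $L\ge2$.

The claim allows us to apply lemma \ref{split} and theorem \ref{thm2}. They show that $r+\delta=\sum_j\rho_\delta(\cdot-jL)$. The last equation in \eqref{per} then reads $\mathcal L(\delta)=L$, so $\delta=\delta(q)$ by lemma \ref{mono}. The first equation determines $u$ up to a constant.
\end{proof}

The overlap of $u_{\rm b}$ is $-2u_{\rm b}(\xi+\pi/2)$, which is even and increasing on $[0,\pi]$. By what we have just proved, $u_{\rm b}$ and $u_\pi$ differ by a translation and a constant. Both are odd and have their largest overlap at $\xi=\pi$, so $u_\pi=u_{\rm b}$.

The substitution $(u,q)\mapsto(-u(\cdot+\pi),2\pi-q)$ preserves \eqref{ad}, the overlap $R$, and properties (a) and (b). It fixes $(u_{\rm b},\pi)$. We use it to define $u_q$ for $q\in(\pi,2\pi)$. The curve is then continuous on $(0,2\pi)$, and (i) holds along all of it.

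\begin{proof}[Proof of theorem \ref{thm1}{\rm(ii)} and of $C^1$ regularity]
By symmetry it suffices to compute the kernel for $q\le\pi$. Let $\delta=\delta(q)$, let $w$ and $z$ be as in lemma \ref{mono}, and put $\bar w=\sum_jw(\cdot-jL)$. Let $\eta$ be an $L$-periodic solution of the linearized equation in the variables \eqref{resc}, and let $v(s)=\eta(s-\frac12)-\eta(s+\frac12)$. The computation leading to \eqref{per} gives
$$\eta'=\delta_1-\chi*(\bar wv),\qquad v+\delta_1=\Lambda*(\bar wv),\qquad\delta_1=\frac1L\int_Jwv .$$
By \eqref{room}, $\Lambda*(\bar wv)=\Lambda*(wv)$ on $J$. Together with \eqref{z}, this shows that $\sqrt w\,(v-\delta_1z)\in\ker(A-I)$. By lemma \ref{spec}, $v=\delta_1z+Cr_\delta'$ on $J$ for some constant $C$. Multiplying by $w$ and integrating, we get $L\delta_1=m'(\delta)\delta_1$. Lemma \ref{mono} gives $m'(\delta)<L$, so $\delta_1=0$. Hence $\bar wv=C\bar f'$ and $\eta'=Cy''$. The kernel is thus spanned by $1$ and $u_q'$, and contains no nonzero odd function.

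The right side of \eqref{ad} defines a $C^1$ map from $X_2\times\R$ to $X_0$ \cite[lemma 2]{james}. The linearization of \eqref{ad} at $u_q$ is a compact perturbation of the isomorphism $d^2/d\xi^2:X_2\to X_0$. It is injective, hence invertible. By the implicit function theorem, the solutions near each point $(u_q,q)$ form a $C^1$ graph over $q$, and this graph must coincide with our continuous curve. So the curve is $C^1$, it is open in the solution set, and it agrees with the branch of \cite{james} near $q=\pi$. It is also closed and connected, being the graph of a continuous map on $(0,2\pi)$.
\end{proof}

\begin{remark}
Some restriction is needed in {\rm(i)}. If $j\ge2$ is an integer and $jq\notin2\pi\Z$, then $j^{2/(\alpha-1)}u_{jq}(j\xi)$ also solves \eqref{ad}, with the index $jq$ taken modulo $2\pi$. This solution has $j$ contact intervals per period.
\end{remark}

\subsection{Qualitative properties}

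\begin{proof}[Proof of theorem \ref{thm1}{\rm(iii)}]
Let $q<\pi$, $\delta=\delta(q)$ and $a=a(\delta)$, and define
\begin{equation}\label{ell}
\ell(q)=\pi-q\,(a+\tfrac12).
\end{equation}
The bounds on $\ell(q)$ are equivalent to $1/2<a\le L/4$, which we know from \eqref{room}. By \eqref{y}, $y'=\delta>0$ for $a+1/2\le|s|\le L/2$. For $0<s<a+1/2$ we have
$$y''(s)=f_\delta(s-\tfrac12)-f_\delta(s+\tfrac12)>0 ,$$
because $f_\delta$ is even and strictly decreasing on $[0,a]$. Since $y$ is odd and $\xi=\pi+qs$, this gives the stated shape of $u_q$.

By lemma \ref{glue}, $r<0$ exactly outside $[-a,a]+L\Z$. As $a>1/2$, both $r(s-\frac12)$ and $r(s+\frac12)$ are negative if and only if $s\in(a+\frac12,L-a-\frac12)+L\Z$. In the variable $\xi$, this set is $(-\ell(q),\ell(q))+2\pi\Z$.
\end{proof}

\begin{remark}
The compactons of \cite[section 3.3]{james} were extracted from $u_q$ under the condition $2\ell(q)\ge q$, found there numerically to hold for $q$ below about $1.8$ when $\alpha=3/2$. This condition is not needed: $u_q$ is a train of compactons for every $q\le\pi$.
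\end{remark}

\subsection{Long wave limit}

\begin{proof}[Proof of theorem \ref{thm1}{\rm(iv)}]
Below, $C$ denotes positive constants that depend only on $\alpha$. The map $\delta\mapsto\rho_\delta\in E$ is $C^1$ on $[0,\delta_*]$. Hence
\begin{equation}\label{lip}
\|\rho_\delta-\rho_0\|_\infty\le C\delta ,
\end{equation}
and there is $S>0$ with $\rho_\delta(S)\le e^{-1}$ for all $\delta\in[0,\delta_*]$. Since $\rho_\delta(s)\le\rho_\delta(s-1)^\alpha$ for $s\ge1$, we obtain as in \cite{ep}
\begin{equation}\label{up}
\rho_\delta(S+j)\le\exp(-\alpha^j),\qquad j=0,1,2,\dots
\end{equation}
By \eqref{lip}, $|f_\delta-f_0|\le C\delta\max(\rho_\delta,\rho_0)^{\alpha-1}$. With \eqref{up}, this gives $\|f_\delta-f_0\|_{L^1}\le C\delta$.

From \eqref{wave} we have $y_{\rm sol}(s)=-\int_0^s\chi*f_0$ and $m(0)=2k_\alpha$. Therefore
$$\delta(q)=\frac{q\,m(\delta(q))}{2\pi}=\frac{k_\alpha}\pi\,q+O(q^2).$$
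For $\xi\in[0,2\pi]$, formula \eqref{y} reads
$$q^{\frac2{\alpha-1}}u_q(\xi)=\frac{m(\delta)}{2\pi}(\xi-\pi)-\int_0^{(\xi-\pi)/q}\chi*f_\delta ,$$
and \eqref{lw} follows. The two approximating terms in \eqref{lw} have opposite signs and modulus at most $k_\alpha$. Their sum at $\xi=\pi-\sqrt q$ tends to $k_\alpha$. This proves the assertion on $\|u_q\|_\infty$.

By \eqref{ell}, $N(q)=2a+1$ with $a=a(\delta(q))$, so it remains to estimate $a$. From $\rho_\delta(a)=\delta$ and \eqref{up} we get
$$a\le\log_\alpha\log(1/\delta)+C .$$
For the opposite bound, let $s\ge1$ and $0<\varepsilon\le1$. Keeping only the interval $[s-\varepsilon,s]$ in the convolution gives
$$\rho_0(s+1-\varepsilon)\ge\tfrac12\varepsilon^2\rho_0(s)^\alpha .$$
Apply this at $s_j=j+2^{-j}$ with $\varepsilon=2^{-j-1}$. The numbers $b_j=-\log\rho_0(s_j)$ then satisfy $b_{j+1}\le\alpha b_j+(2j+3)\log2$, so $b_j\le C\alpha^j$. Taking $j=\lceil a\rceil$ and using \eqref{lip}, we find
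$$\exp(-C\alpha^j)\le\rho_0(a)\le C\delta .$$
Hence $a\ge\log_\alpha\log(1/\delta)-C$ for small $\delta$. Since $\delta(q)\sim k_\alpha q/\pi$, this proves \eqref{Nq}.
\end{proof}

\section{Discussion}\label{sec4}

The waves studied here are organized by one parameter, the gap $\delta$ at unit speed. Negative gaps give the solitary waves of a precompressed chain, and $\delta=0$ gives the Hertzian solitary wave. Positive gaps give compactons, which reduce to successive binary collisions for $\delta\ge\delta_*$. As $\delta$ runs through $(0,\delta_*]$, periodic trains of these compactons describe the branch of \cite{james} exactly once, from the long wave limit to the binary oscillation.

Two questions remain open. First, we have not excluded periodic waves with one contact interval per period that satisfy neither (a) nor (b). Second, our nondegeneracy results concern the equation for the wave profile and do not imply dynamical stability. In particular, they do not explain the instability observed numerically in \cite{james} below $q\approx0.9$ for $\alpha=3/2$. They do show that this threshold is not accompanied by a fold or a bifurcation among odd travelling waves with the same period.

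\end{document}
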